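\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Soap Bubbles on Walls and in Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the multi-bubble problem for $k$ bubbles attached to $m$ flat walls in $\R^n$, for $k+m\le n+1$, arbitrary volumes, and all contact angles for which an explicit Gram matrix is positive definite. The unique least-energy cluster is a power diagram of $k$ balls. In three dimensions this includes double and triple bubbles on a plane and double bubbles in a wedge. The proof combines a comparison over all M\"obius images of a cluster, a first-moment inequality for partitions of a container, and a rigidity argument in which the energy coefficients are varied.
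\end{abstract}

\section{Introduction}

Soap bubbles seldom stay in the air for long. They settle on a table or gather along the edge of a sink, and there they take new shapes. Most of the mathematics of bubble clusters concerns the ones still in the air. Sullivan conjectured that for $k\le n+1$ the least-area way to enclose and separate $k$ volumes in $\R^n$ is the \emph{standard} cluster, whose films are all spherical or flat~\cite{SM}. The double bubble in $\R^3$ was settled by Hutchings, Morgan, Ritor\'e and Ros~\cite{HMRR}, and Milman and Neeman proved minimality for $k\le\min(5,n)$~\cite{MN1,MN2}. This year Wang treated all $k\le n$~\cite{Wang}, and the full conjecture was proved in~\cite{Xu,Crit1,Crit2}. It has since been extended to complete manifolds without boundary under lower Ricci bounds~\cite{LG}.

In this paper we study clusters that have landed. The container is a half-space, a wedge or a corner. Each unit of wall area covered by a bubble lowers the energy by the cosine of a prescribed contact angle, which may depend on both the bubble and the wall. For one bubble this is the classical sessile drop problem, solved by a truncated ball both on a plane~\cite{Win,Gon} and in a corner~\cite{ZAT}. For several bubbles meeting a plane at right angles, reflection reduces the problem to Sullivan's. Reflection does not handle other angles. Equilibrium shapes of compound sessile drops have been studied in fluid mechanics~\cite{MAP,Nee}, but in three or more dimensions we know of no proof that one is a global minimizer for oblique contact angles, even with two bubbles. Which cluster has least energy?

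We show that the answer is a spherical cluster in which every bubble touches every other bubble and every wall, provided that the coefficients satisfy one algebraic condition. Competitors need not be connected, symmetric or smooth. For a common contact angle $\theta$, the result covers, with arbitrary volumes,
\begin{itemize}
\item double bubbles on a plane in $\R^3$, for $30^\circ<\theta<150^\circ$;
\item triple bubbles on a plane in $\R^3$, for $\cos^2\theta<2/3$;
\item double bubbles in a wedge of angle $\beta<\pi$ in $\R^3$, for $|\cos\theta|<\frac{\sqrt3}{2}\sin\frac\beta2$;
\item any $k\le n$ bubbles on a hyperplane in $\R^n$, for $\cos^2\theta<(k+1)/2k$.
\end{itemize}
The first range consists of exactly the angles at which the triple junction can meet the wall transversally. For one drop in a wedge, our condition is that of Concus and Finn~\cite{CF}. We make no claim when the condition fails. We also allow unequal surface tensions, as Lawlor did for the free double bubble~\cite{Law}.

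Our plan of proof comes from the recent solutions of Sullivan's conjecture. They follow the perimeter deficit of a cluster through all of its M\"obius images and show that it is a supersolution of an elliptic equation on hyperbolic space. We use one theorem of Xu~\cite{Xu}, stated below as Lemma~\ref{lem:xu}, and we adapt Xu's barrier arguments and an integral representation from Lu, Wang, Wang, Xia and Zhang~\cite{LG}. Walls require three additions. The comparison function must depend on the position of the container. The moment inequality must be sharp inside a fixed container; we obtain it by treating the solid behind each wall as an extra cell and sending its site to infinity. Finally, that limit loses the equality case, so uniqueness needs a separate argument.

\section{The equilibrium conditions}

Let $n\ge2$ and $k,m\ge1$. Given linearly independent unit vectors $N_1,\dots,N_m\in\R^n$, put $g_\alpha(y)=N_\alpha\cdot y$. The \emph{container} is $K=\{y: g_\alpha(y)>0\text{ for all }\alpha\}$, and its \emph{walls} $K_\alpha$ are its relatively open facets. A \emph{cluster} $\Omega$ consists of disjoint sets $\Omega_1,\dots,\Omega_k\subset K$ of finite perimeter and finite positive volume, taken up to null sets. The rest of $K$ is $\Omega_0$. Using reduced boundaries, define the films $\Sigma_{ij}=K\cap\partial^*\Omega_i\cap\partial^*\Omega_j$ and the wetted regions $S_{i\alpha}=K_\alpha\cap\partial^*\Omega_i$. The energy is
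\[
E(\Omega)=\sum_{0\le i<j\le k}\sigma_{ij}\,\mathcal H^{n-1}(\Sigma_{ij})-\sum_{i=1}^k\sum_{\alpha=1}^m b_{i\alpha}\,\mathcal H^{n-1}(S_{i\alpha}).
\]
For soap bubbles, $\sigma_{ij}=1$ and $b_{i\alpha}=\cos\theta_{i\alpha}$.

We call the coefficients \emph{admissible} if there are linearly independent vectors $w_1,\dots,w_k,\nu_1,\dots,\nu_m$ in $\R^{n+1}$ such that, with $w_0=0$,
\begin{equation}\label{eq:adm}
|w_i-w_j|=\sigma_{ij},\qquad w_i\cdot\nu_\alpha=-b_{i\alpha},\qquad \nu_\alpha\cdot\nu_\beta=N_\alpha\cdot N_\beta .
\end{equation}
Equivalently, $k+m\le n+1$ and the Gram matrix prescribed by~\eqref{eq:adm} is positive definite. We assume this throughout. For soap bubbles on one wall, a Schur complement turns positive definiteness into
\[
\sum_i\cos^2\theta_i-\frac1{k+1}\Bigl(\sum_i\cos\theta_i\Bigr)^2<\frac12 .
\]
For a common angle in a wedge, the same calculation applies with $\cos\theta/\sin\frac\beta2$ in place of $\cos\theta$. This gives the ranges in the introduction.

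Let $\Q$ be the space of functions $f(y)=\gamma+u\cdot y-\frac\kappa2|y|^2$. It carries the bilinear form
\begin{equation}\label{eq:form}
(f,f')=u\cdot u'+\kappa\gamma'+\kappa'\gamma=\nabla f(y)\cdot\nabla f'(y)+\kappa f'(y)+\kappa' f(y)
\end{equation}
of signature $(n+1,1)$, where $y$ is arbitrary. The \emph{power diagram} of $f_1,\dots,f_k\in\Q$, with $f_0=0$, has cells
\[
\Omega_i=\{y\in K: f_i(y)>f_j(y)\text{ for all }j\ne i\}.
\]
These are the spherical Voronoi partitions of~\cite{MN1}, restricted to $K$. The next lemma contains the force balance at junctions, the Young--Laplace equation with pressures $(n-1)\kappa_i$, and Young's law at the wall.

\begin{lemma}\label{lem:stationary}
Suppose that $(f_i-f_j,f_i-f_j)=\sigma_{ij}^2$ for all $i\ne j$. Let $X$ be a smooth compactly supported vector field, tangent to $K_\alpha$, whose support meets $\partial K$ only in $K_\alpha$. Then the power diagram satisfies
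\[
\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\operatorname{div}_{\Sigma_{ij}}X+\sum_i(f_i,g_\alpha)\int_{S_{i\alpha}}\operatorname{div}_{K_\alpha}X=(n-1)\sum_i\kappa_i\int_{\Omega_i}\operatorname{div}X .
\]
\end{lemma}

Accordingly, we call $f_1,\dots,f_k$ \emph{fitted} if the functions $f_i,g_\alpha$ have the same Gram matrix as the vectors $w_i,\nu_\alpha$. A \emph{standard cluster} in $K$ is the power diagram of a fitted family with every $\kappa_i>0$. For soap bubbles this means
\[
f_i(y)=\frac{r_i^2-|y-p_i|^2}{2r_i},\qquad |p_i-p_j|^2=r_i^2+r_j^2-r_ir_j,\qquad N_\alpha\cdot p_i=-r_i\cos\theta_{i\alpha}.
\]
Here $-f_i$ is Eppstein's radial power distance~\cite{Epp} to the ball with center $p_i$ and radius $r_i$.

\begin{lemma}\label{lem:exist}
For any $k$ positive volumes there is a standard cluster with those volumes. It is unique up to isometries of $\R^n$ that preserve each $g_\alpha$.
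\end{lemma}

Both lemmas have known counterparts without walls~\cite{MN1,Mon}, and their proofs are in the appendix.

\section{M\"obius images}

We parametrize stereographic projections by the points $z=(x,t)$, $x\in\R^n$, $t>0$, of the half-space model of hyperbolic $(n+1)$-space. Put
\[
\omega_z(y)=\frac{2t}{t^2+|y-x|^2},\qquad \xi_z(y)=\bigl(\omega_z(y)(y-x),\ t\omega_z(y)-1\bigr)\in\Sph^n .
\]
The map $\xi_z$ pulls the round metric back to $\omega_z^2|dy|^2$. We call volume and area in this metric \emph{$z$-volume} and \emph{$z$-area}. For functions of $z$, the symbol $\Delta$ denotes the hyperbolic Laplacian, and $\nabla$ denotes the gradient in the orthonormal frame $(t\partial_{x_1},\dots,t\partial_{x_n},-t\partial_t)$. Direct calculation gives
\[
\nabla\omega_z=\omega_z\xi_z,\qquad \Delta\omega_z^s=s(s-n)\omega_z^s .
\]
Let $V_i(z)$ be the $z$-volume of $\Omega_i$, let $V=(V_1,\dots,V_k)$, and let $\E(z)$ be the energy computed with $z$-areas. For a set $U$ write $M(U)=\int_U\xi_z\omega_z^n\,dy$ for its first moment on the sphere. Then
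\begin{equation}\label{eq:harm}
\Delta V_i=0,\qquad \nabla V_i=nM(\Omega_i),\qquad (\Delta+n-1)\E=0 .
\end{equation}

For $f\in\Q$ define $\hat f(z)=-(f,1/\omega_z)=f(x)/t-\kappa t/2$. Expanding $f$ around $x$ and using~\eqref{eq:form}, we get
\begin{equation}\label{eq:hat}
\omega_z f=\hat f+\nabla\hat f\cdot\xi_z,\qquad \nabla\hat f\cdot\nabla\hat f'=(f,f')+\hat f\hat f' .
\end{equation}
For each $z$, this identifies $\Q$ with the affine functions on $\Sph^n$. The position of the container is recorded by $\tau(z)=(\hat g_1(z),\dots,\hat g_m(z))$.

Volumes and areas of power diagrams can be computed from flat polyhedra. On $\R^{n+1}$ consider the densities
\[
\mu(Y)=\frac{2^n}{B_n}(1+|Y|^2)^{-n-1/2},\qquad \tilde\mu(Y)=\frac{2^{n-1}}{B_{n-1}}(1+|Y|^2)^{-n+1/2},
\]
where $B_s=\int_\R(1+u^2)^{-s-1/2}du$. We also write $\mu$ for the measure with density $\mu$. Since $B_n/B_{n-1}=(2n-2)/(2n-1)$,
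\begin{equation}\label{eq:stein}
\operatorname{grad}\tilde\mu=-(n-1)Y\mu .
\end{equation}

\begin{lemma}\label{lem:flat}
Let $\phi_1,\dots,\phi_d\in\Q$ have the same Gram matrix as linearly independent vectors $u_1,\dots,u_d\in\R^{n+1}$, and let $C\subset\R^d$ be a polyhedral cone. Then the $z$-volume of $\{y:(\phi_l(y))_l\in C\}$ is the $\mu$-measure of $\{Y:(\hat\phi_l(z)+u_l\cdot Y)_l\in C\}$. If $C$ has dimension $d-1$, the $z$-area of the first set is the integral of $\tilde\mu$ over the second.
\end{lemma}

For the cones of a regular simplex, the volume formula is Lemma~2.4 of~\cite{LG}. We prove the general statement in the appendix. In particular, $\mu$ has total mass $|\Sph^n|$.

\section{The comparison function}

For $a\in\R^k$ and $\tau\in\R^m$, with $a_0=0$, put
\[
P_\tau=\{Y:\tau_\alpha+\nu_\alpha\cdot Y\ge0\text{ for all }\alpha\},\qquad
\Psi(a,\tau)=\int_{P_\tau}\max_{0\le i\le k}(a_i+w_i\cdot Y)\,d\mu .
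\]
Let $C_i=C_i(a,\tau)$ be the part of $P_\tau$ on which the $i$th term is maximal. By linear independence, $C_i$ shares a facet with every other $C_j$, and has a facet on every wall of $P_\tau$. Let $A^*_{ij}>0$ and $A^*_{i\alpha}>0$ be the integrals of $\tilde\mu$ over these facets. The divergence theorem and~\eqref{eq:stein} give
\begin{equation}\label{eq:div}
(n-1)\int_{C_i}Y\,d\mu=\sum_{j\ne i}A^*_{ij}\frac{w_i-w_j}{\sigma_{ij}}+\sum_\alpha A^*_{i\alpha}\nu_\alpha .
\end{equation}

\begin{lemma}\label{lem:profile}
The function $\Psi$ is smooth, $\partial\Psi/\partial a_i=\mu(C_i)$, and the Hessian $F=\Psi_{aa}$ is positive definite. If $v_1,\dots,v_k>0$ and $\sum v_i<\mu(P_\tau)$, there is a unique $a=a(v,\tau)$ with $\Psi_a=v$, and it depends smoothly on $(v,\tau)$. The function $I(v,\tau)=(n-1)(\Psi(a,\tau)-a\cdot v)$ has the following properties.
\begin{enumerate}
\item It is the maximum of $(n-1)\sum_i\int_{U_i}w_i\cdot Y\,d\mu$ over partitions $U_0,\dots,U_k$ of $P_\tau$ with $\mu(U_i)=v_i$ for $i\ge1$. The cells $C_i$ attain this maximum.
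\item $|I(v,\tau)|\le C|v|^{(n-1)/n}$ and $|I(v,\tau)-I(v',\tau)|\le C|v-v'|^{(n-1)/n}$, with $C$ independent of $\tau$.
\item The power diagram of any fitted family satisfies $a_i(V(z),\tau(z))=\hat f_i(z)$ and $\E(z)=I(V(z),\tau(z))$ for all $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\zeta$, linear in $(a,\tau)$, with $w_i\cdot\zeta=a_i$ and $\nu_\alpha\cdot\zeta=\tau_\alpha$. Then $\Psi=\int_{P_0}\max_i(w_i\cdot Y)\,\mu(Y-\zeta)\,dY$, which is smooth. Differentiating the original formula gives $\partial\Psi/\partial a_i=\mu(C_i)$ and, with $h_0=0$,
\[
h^TFh=\sum_{i<j}\frac{(h_i-h_j)^2}{\sigma_{ij}}\int_{C_i\cap C_j}\mu\,d\mathcal H^n .
\]
So $F$ is positive definite. With $v_0=\mu(P_\tau)-\sum_{i\ge1} v_i$ we have $\Psi-a\cdot v\ge\sum_{i\ge0}v_i(\max_ja_j-a_i)-C$. Thus $\Psi-a\cdot v$ has a unique minimum in $a$, which is smooth by the implicit function theorem.

For (1), integrate $a_i+w_i\cdot Y\le\max_j(a_j+w_j\cdot Y)$ over $U_i$ and sum. For any set $U$ and any $R>0$ we have $\int_U|Y|\,d\mu\le R\mu(U)+CR^{1-n}$, and therefore
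\begin{equation}\label{eq:tail}
\int_U|Y|\,d\mu\le C\mu(U)^{(n-1)/n}.
\end{equation}
A partition with masses $v$ can be changed into one with masses $v'$ on a set of mass $O(|v-v'|)$, so (2) follows from (1) and~\eqref{eq:tail}.

For (3), Lemma~\ref{lem:flat} shows that the diagram has $z$-volumes $\mu(C_i)$ and $z$-areas $A^*_{ij},A^*_{i\alpha}$, at $a_i=\hat f_i(z)$. Take the scalar product of~\eqref{eq:div} with $w_i$ and sum. The left side becomes $I$, and by~\eqref{eq:adm} the right side becomes $\E$.
\end{proof}

By Lemma~\ref{lem:flat}, the $z$-volume of $K$ is $\mu(P_{\tau(z)})$. For an arbitrary cluster we may therefore define smooth functions
\[
a(z)=a(V(z),\tau(z)),\qquad \I(z)=I(V(z),\tau(z)),\qquad D(z)=\E(z)-\I(z).
\]
We call $D$ the \emph{deficit}. Write $G=\Psi_{a\tau}$. Differentiating $V=\Psi_a(a,\tau)$ gives
\begin{equation}\label{eq:moment}
nM(\Omega_i)=\nabla V_i=\sum_jF_{ij}\nabla a_j+\sum_\alpha G_{i\alpha}\nabla\tau_\alpha .
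\end{equation}

At any one point $z$, the cluster can be matched by a fitted diagram. Add the positive semidefinite matrix $(a,\tau)(a,\tau)^T$ to the Gram matrix of the $w_i,\nu_\alpha$. The result is positive definite of order at most $n+1$, and by~\eqref{eq:hat} its last block is the Gram matrix of the $\nabla\tau_\alpha$. Hence it is the Gram matrix of linearly independent vectors $c_1,\dots,c_k,\nabla\tau_1,\dots,\nabla\tau_m\in\R^{n+1}$. By~\eqref{eq:hat} again, the functions $f_i=(a_i+c_i\cdot\xi_z)/\omega_z$ are fitted. We call their diagram $\Omega^*$ the \emph{model at $z$}. It has the same $z$-volumes as $\Omega$, though its cells may be unbounded. By Lemma~\ref{lem:profile}(3), it satisfies~\eqref{eq:moment} at $z$ with $c_j$ in place of $\nabla a_j$.

\section{Moments inside a container}

Fix positive numbers $v_0,\dots,v_{q-1}$ with sum $|\Sph^n|$, where $2\le q\le n+2$. For \emph{sites} $d_1,\dots,d_{q-1}\in\R^{n+1}$, with $d_0=0$, let
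\[
J(d)=\inf_{s\in\R^q}\Bigl\{\int_{\Sph^n}\max_j(s_j+d_j\cdot\xi)\,d\xi-\sum_js_jv_j\Bigr\}.
\]
Every partition $\Pi$ of the sphere with volumes $v_j$ satisfies $\sum_jd_j\cdot M(\Pi_j)\le J(d)$.

\begin{lemma}[{Xu \cite[Theorem 3.1 and (3.2)]{Xu}}]\label{lem:xu}
The square $J^2$ is a concave function of the Gram matrix $(d_j\cdot d_l)_{j,l\ge1}$ on the positive semidefinite cone, and is $C^2$ in its interior. If $d_1,\dots,d_{q-1}$ are linearly independent, the infimum is attained, and the regions on which the terms $s_j+d_j\cdot\xi$ are maximal then have volumes $v_j$.
\end{lemma}

Xu normalizes the sites to have sum zero. This is equivalent, since a common translation of the sites does not change $J$.

For independent sites, the regions in the lemma form an \emph{optimal} partition $\Pi$, one with $\sum d_j\cdot M(\Pi_j)=J(d)>0$. This linear function of $d$ touches $J$ from below, so $M(\Pi_j)$ is the gradient of $J$ in $d_j$. The function $J=\sqrt{J^2}$ is also concave in the Gram matrix. If the symmetric matrix $\Lambda/2$ is its gradient in that variable, then for all sites $d'$,
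\begin{equation}\label{eq:tangent}
M(\Pi_j)=\sum_l\Lambda_{jl}d_l,\qquad J(d')-J(d)\le\frac12\sum_{j,l}\Lambda_{jl}(d'_j\cdot d'_l-d_j\cdot d_l).
\end{equation}

For a $k$-tuple $c$ of vectors, write $F[c]=\sum_{i,j}F_{ij}\,c_i\cdot c_j$.

\begin{lemma}\label{lem:moment}
Let $\Omega$ be a cluster, and let $c_1,\dots,c_k$ be the vectors defining the model at $z$. Then $F[\nabla a]\le F[c]$ at $z$. If equality holds, $\Omega$ maximizes $\sum_i\nabla a_i(z)\cdot M(U_i)$ among all measurable partitions $U$ of $K$ with the same $z$-volumes.
\end{lemma}

\begin{proof}
We work on the sphere by means of $\xi_z$. Divide the complement of $K$ into regions $O_1,\dots,O_m$, where $g_\alpha$ is the least of the wall functions on $O_\alpha$. Together with $\Omega^*$ they form a partition $\Pi^*$ into $q=k+m+1\le n+2$ cells of positive volume. Define $J$ with these volumes. For $T>0$, use the linearly independent sites
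\[
d^T=(c_1,\dots,c_k,-T\nabla\tau_1,\dots,-T\nabla\tau_m).
\]
With the offsets $a_i$ and $-T\tau_\alpha$, the terms in the definition of $J$ are $\omega_zf_i$ and $-T\omega_zg_\alpha$. Call them \emph{scores}. The \emph{loss} of a partition is the integral of the highest score minus the score of the cell to which the point belongs.

The loss $\delta_T$ of $\Pi^*$ has no contribution from $K$. Outside $K$ its integrand is $\omega_z(\max_if_i+T\min_\alpha g_\alpha)_+$, so $\delta_T\to0$ as $T\to\infty$ by dominated convergence. Testing the infimum with our offsets gives
\begin{equation}\label{eq:upper}
J(d^T)\le\sum_jd^T_j\cdot M(\Pi^*_j)+\delta_T .
\end{equation}
An optimal partition $\Pi^T$ minimizes the loss for its volumes, so its loss is at most $\delta_T$. At almost every point, for large $T$, the score selected by $\Pi^*$ exceeds all others by a positive amount independent of $T$. It follows that $\Pi^T\to\Pi^*$ in measure, and hence $M(\Pi^T_i)\to M(\Omega^*_i)$.

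Now compare the first formula in~\eqref{eq:tangent} with~\eqref{eq:moment} for the model. Since the $c_j$ and $\nabla\tau_\alpha$ are linearly independent, the matrices $\Lambda$ belonging to $d^T$ satisfy
\[
n\Lambda_{ij}\to F_{ij},\qquad -nT\Lambda_{i,k+\alpha}\to G_{i\alpha}\qquad(1\le i,j\le k).
\]

Let $U$ be any partition of $K$ with the given $z$-volumes. Form $d'$ from $d^T$ by replacing the $c_i$ with arbitrary vectors $c'_i$. Bound $J(d')$ from below using the partition $(U,O)$, and bound $J(d^T)$ from above by~\eqref{eq:upper}. The terms from the regions $O_\alpha$ cancel, and~\eqref{eq:tangent} yields
\begin{multline*}
\sum_ic'_i\cdot M(U_i)-\sum_ic_i\cdot M(\Omega^*_i)-\delta_T\\
\le\frac12\sum_{i,j\le k}\Lambda_{ij}(c'_i\cdot c'_j-c_i\cdot c_j)-T\sum_{i,\alpha}\Lambda_{i,k+\alpha}(c'_i-c_i)\cdot\nabla\tau_\alpha .
\end{multline*}
Multiply by $n$, let $T\to\infty$, and substitute the moments of the model. We obtain
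\begin{equation}\label{eq:key}
\sum_ic'_i\cdot\Bigl(nM(U_i)-\sum_\alpha G_{i\alpha}\nabla\tau_\alpha\Bigr)\le\frac12F[c']+\frac12F[c].
\end{equation}
For $U=\Omega$ and $c'=\nabla a$, the left side is $F[\nabla a]$ by~\eqref{eq:moment}. This proves the inequality. If equality holds, then $\Omega$ attains the bound~\eqref{eq:key}, which is valid for every $U$ with the same $c'$.
\end{proof}

\begin{lemma}\label{lem:super}
For every cluster, $(\Delta+n-1)D=(n-1)(F[\nabla a]-F[c])\le0$.
\end{lemma}

\begin{proof}
Since $\Psi_a=V$, we have $\nabla\I=(n-1)(\sum\Psi_{\tau_\alpha}\nabla\tau_\alpha-\sum a_i\nabla V_i)$. Taking the divergence and using $\Delta V=0$ and~\eqref{eq:moment}, we find
\[
\frac{\Delta\I}{n-1}=\sum_\alpha\Psi_{\tau_\alpha}\Delta\tau_\alpha+\sum_{\alpha,\beta}\Psi_{\tau_\alpha\tau_\beta}\nabla\tau_\alpha\cdot\nabla\tau_\beta-F[\nabla a].
\]
At a given point $z$, the two sums and $\I$ itself have the same values for $\Omega$ as for the model at $z$. The model has $\nabla a=c$ there, and it has $\I=\E$ everywhere, so it satisfies $(\Delta+n-1)\I=0$. Subtraction shows that $\Omega$ satisfies $(\Delta+n-1)\I=(n-1)(F[c]-F[\nabla a])$. The claim follows from~\eqref{eq:harm}.
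\end{proof}

\section{The sign of the deficit}

Let $\rho$ be the hyperbolic distance from $o=(0,1)$, so that $\cosh\rho=(1+t^2+|x|^2)/2t$. The function
\[
\psi(z)=\int_{\R^n}\omega_o\,\omega_z^{n-1}\,dy
\]
is a positive solution of $(\Delta+n-1)\psi=0$. It depends only on $\rho$, being the integral of a power of the Poisson kernel $\omega_z/\omega_o$ over the round sphere. Because $|y|^{2-2n}$ is not integrable at the origin, Fatou's lemma along $z=(0,t)$, $t\to0$, gives
\begin{equation}\label{eq:psi}
e^{(n-1)\rho}\psi\to\infty\qquad\text{as }\rho\to\infty .
\end{equation}
If $(\Delta+n-1)h\le0$, then $u=h/\psi$ satisfies $\Delta u+2\nabla\log\psi\cdot\nabla u\le0$. So $u$ obeys the strong minimum principle.

\begin{lemma}\label{lem:positive}
For every cluster, $D\ge0$.
\end{lemma}

\begin{proof}
We begin with a bounded polyhedral cluster. Then $|D|\le C_0$ for some constant, because $I$ is bounded and every hyperplane has $z$-area at most $|\Sph^{n-1}|$. There is a compact set $Z$ with $\mathcal H^{n-1}(Z)=0$ such that each $y\notin Z$ has a neighborhood of one of the three types below. We claim that $D\ge-O(t^{n-1})$ as $z\to(y,0)$.

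The complement of the neighborhood has $z$-volume $O(t^n)$, and meets each hyperplane in $z$-area $O(t^{n-1})$. We estimate $\I=(n-1)\sum\int_{C_i}w_i\cdot Y\,d\mu$, using $\int Y\,d\mu=0$. By~\eqref{eq:tail}, sets of mass $O(t^n)$ contribute only $O(t^{n-1})$.
\begin{itemize}
\item The neighborhood misses $\Omega_1,\dots,\Omega_k$, or lies in one of them. Then $\E$ and $\I$ are both $O(t^{n-1})$.

\item A hyperplane, of $z$-area $A$, divides the neighborhood between $\Omega_i$ and $\Omega_j$. Up to $O(t^{n-1})$, we have $\E=\sigma_{ij}A$ and $\I=(n-1)\int_{C_i}(w_i-w_j)\cdot Y\,d\mu$. After a change of mass $O(t^n)$, the mass of $C_i$ is the $z$-volume of one side of the hyperplane. Among sets of that mass, the integral is largest for a half-space with inner normal $w_i-w_j$. By~\eqref{eq:stein} and Lemma~\ref{lem:flat}, this gives $\I\le\sigma_{ij}A+O(t^{n-1})$.

\item The hyperplane of $K_\alpha$, of $z$-area $A$, divides the neighborhood between $\Omega_i$, $i\ge1$, and the complement of $K$. Then $C_i$ fills the half-space $\{\tau_\alpha+\nu_\alpha\cdot Y\ge0\}$ except for mass $O(t^n)$. Up to $O(t^{n-1})$, we get $\I=(w_i\cdot\nu_\alpha)A=-b_{i\alpha}A=\E$.
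\end{itemize}
This proves the claim. As $|x|+t\to\infty$, we have $\omega_z=O(e^{-\rho})$ on the bounded cells, so $D=O(e^{-(n-1)\rho})$ by Lemma~\ref{lem:profile}(2). By~\eqref{eq:psi}, $\liminf D/\psi\ge0$ at every ideal point outside $Z$.

Cover $Z$ by finitely many open balls whose radii satisfy $\sum r_l^{n-1}<\varepsilon$. Let $h(z)$ be $C_0/|\Sph^{n-1}|$ times the total $z$-area of their boundary spheres, so that $(\Delta+n-1)h=0$. When $z$ lies on the hemisphere above one of the balls, $\xi_z$ maps the corresponding sphere to an equator, and $h\ge C_0$. The minimum principle for $(D+h)/\psi$ now gives $D+h\ge0$ outside all of the hemispheres. Any fixed $z$ lies outside them for small $\varepsilon$, and $h(z)=O(\varepsilon)$. Thus $D\ge0$.

For a general cluster, it suffices to approximate $V(z)$ and $\E(z)$ by their values on bounded polyhedral clusters. First intersect $\Omega_1,\dots,\Omega_k$ with a large cube. Their volumes are finite, so the cube can be chosen to create arbitrarily little new area. Next, by Braides, Conti and Garroni~\cite{BCG}, a partition of a bounded Lipschitz domain into finitely many sets of finite perimeter is an $L^1$ limit of polyhedral partitions along which the area of each interface converges. Apply this in the intersection of $K$ with a larger cube. The indicator functions of the cells, and of unions of two cells, then converge strictly in $BV$. Hence the $z$-areas of the films converge, and the boundary traces converge in $L^1$~\cite[Theorem 3.88]{AFP}. Extending by $\Omega_0$ outside the cube gives the required approximation.
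\end{proof}

\section{Identifying the minimizers}

It remains to understand when the deficit vanishes, and to return from the sphere to Euclidean space.

\begin{lemma}\label{lem:rigid}
If $\Omega$ minimizes $E$ for its volumes and $D\equiv0$, then $\Omega$ is standard.
\end{lemma}

\begin{proof}
We proceed in three steps.

\emph{All possible contacts occur.} Fix $z$, and let $A_{ij}$ and $A_{i\alpha}$ be the $z$-areas of $\Sigma_{ij}$ and $S_{i\alpha}$. Vectors $w'_i$ near $w_i$ define admissible coefficients through~\eqref{eq:adm}. Apply Lemma~\ref{lem:positive} with those coefficients, and test the maximum in Lemma~\ref{lem:profile}(1) with the unperturbed cells $C_i$. This gives
\[
\sum_{i<j}|w'_i-w'_j|A_{ij}+\sum_{i,\alpha}(w'_i\cdot\nu_\alpha)A_{i\alpha}\ge(n-1)\sum_iw'_i\cdot\int_{C_i}Y\,d\mu ,
\]
with equality at $w'=w$. The gradients in $w'_i$ must therefore agree there. In other words, \eqref{eq:div} holds with $A$ in place of $A^*$, for each $i\ge1$. The vectors $w_i-w_j$ ($j\ne i$) and $\nu_\alpha$ are linearly independent, so $A=A^*$. Thus all $\Sigma_{ij}$, and all $S_{i\alpha}$ with $i\ge1$, have positive area. So does $S_{0\alpha}$, because the wall has infinite area.

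\emph{The cluster is a power diagram.} Fix distinct $i,j\in\{0,\dots,k\}$, and put $h=(a_i-a_j)/\sigma_{ij}$. The cells $C_i$ and $C_j$ lie on opposite sides of their common facet, so
\begin{equation}\label{eq:sides}
V_i\le\mu\{Y_1>-h\},\qquad V_j\le\mu\{Y_1<-h\}.
\end{equation}
Hence $h\to+\infty$ as $z$ descends vertically to a density point of $\Omega_i$. In particular, $h$ is not constant.

By Lemma~\ref{lem:super}, equality holds in Lemma~\ref{lem:moment} at every $z$. So exchanging subsets of $\Omega_i$ and $\Omega_j$ of equal $z$-volume cannot increase $\sum_l\nabla a_l\cdot M(\Omega_l)$. It follows that, for some number $s$, the function $s+\nabla h\cdot\xi_z$ is nonnegative almost everywhere on $\Omega_i$ and nonpositive almost everywhere on $\Omega_j$. If $\nabla h(z)\ne0$, this function is $\omega_z$ times a nonzero element of $\Q$ that vanishes on $\Sigma_{ij}$. As $\Sigma_{ij}$ has positive area, the element is determined up to a positive factor, independently of $z$, and its zero set is a sphere or a hyperplane. Normalize it to $\phi=\phi_{ij}$ with $(\phi,\phi)=1$.

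By~\eqref{eq:hat}, $\nabla h$ is everywhere a multiple of $\nabla\hat\phi$. The level sets of $\hat\phi$ are the hypersurfaces equidistant from a hyperbolic hyperplane. They are connected, so $h$ is constant on each of them. Let $z$ approach a point of $\Sigma_{ij}$ nontangentially, within the level set $\hat\phi=s$. The set $\Omega_i\cup\Omega_j$ has density one at that point, so $V_i+V_j\to|\Sph^n|$. Since $\phi$ separates the two cells, Lemma~\ref{lem:flat} gives $V_i\le\mu\{Y_1>-s\}$ and $V_j\le\mu\{Y_1<-s\}$. Both bounds must be attained in the limit. Then~\eqref{eq:sides} forces $h=s$, and so $h=\hat\phi$.

Set $f_i=\sigma_{i0}\phi_{i0}$. We have shown that $a_i=\hat f_i$ and $f_i-f_j=\sigma_{ij}\phi_{ij}$. Therefore $\Omega$ is the power diagram of the $f_i$, and $(f_i-f_j,f_i-f_j)=\sigma_{ij}^2$.

\emph{The contact angles are correct.} The flows of the fields $X$ in Lemma~\ref{lem:stationary} preserve $K$. Fields supported inside $K$ can vary the $k$ volumes independently. By minimality, there are Lagrange multipliers $\lambda_i$ such that the first variation of $E$ along each $X$ is $\sum\lambda_i\int_{\Omega_i}\operatorname{div}X$. Comparison with Lemma~\ref{lem:stationary} for fields supported inside $K$ gives $\lambda_i=(n-1)\kappa_i$. For the other fields it then gives
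\[
\sum_{i\ge1}\bigl(b_{i\alpha}+(f_i,g_\alpha)\bigr)\int_{S_{i\alpha}}\operatorname{div}_{K_\alpha}X=0 .
\]
So the function equal to $b_{i\alpha}+(f_i,g_\alpha)$ on $S_{i\alpha}$, and to zero on $S_{0\alpha}$, is constant on $K_\alpha$. All of these regions have positive area, so $(f_i,g_\alpha)=-b_{i\alpha}$. The family is therefore fitted.

Finally, let $z=(0,t)$ with $t\to\infty$. Then $\tau=0$, $a_i=f_i(0)/t-\kappa_it/2$, and $V\to0$. The union $C_1\cup\dots\cup C_k$ contains $P_0\cap\{a_i+w_i\cdot Y>0\}$, whose mass would stay bounded away from zero if $\kappa_i\le0$. Hence every $\kappa_i$ is positive.
\end{proof}

We can now assemble the theorem.

\begin{theorem}
Let $n\ge2$, let $K\subset\R^n$ be a container with $m$ walls, and let $\sigma_{ij},b_{i\alpha}$ be admissible coefficients for $k$ bubbles. For any positive volumes $v_1,\dots,v_k$, the standard cluster minimizes $E$ among all clusters in $K$ with those volumes. It is the only minimizer, up to null sets and isometries preserving each $g_\alpha$.
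\end{theorem}

\begin{proof}
Let $\Omega$ be any cluster with these volumes, and let $\Omega^\circ$ be the standard cluster from Lemma~\ref{lem:exist}. Take $z=(0,t)$ and let $t\to\infty$. Then $\tau=0$, and $(t/2)\omega_z$ increases to $1$. For both clusters, $(t/2)^nV\to v$ and $(t/2)^{n-1}\E\to E$. By Lemma~\ref{lem:profile}(2), their values of $\I$ differ by $o(t^{1-n})$. By Lemma~\ref{lem:profile}(3), $\Omega^\circ$ has deficit zero. So the deficit of $\Omega$ satisfies
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}(t/2)^{n-1}D(0,t)=E(\Omega)-E(\Omega^\circ),
\end{equation}
and Lemma~\ref{lem:positive} shows that $\Omega^\circ$ is a minimizer.

Suppose that $D$ is not identically zero. Then $D>0$ everywhere by the strong minimum principle. For $\rho>0$, the function $\sinh^{1-n}\rho$ is annihilated by $\Delta+n-1$. Choose $\varepsilon>0$ with $D\ge\varepsilon\sinh^{1-n}\rho$ on the sphere $\rho=1$. By~\eqref{eq:psi}, the quotient $(D-\varepsilon\sinh^{1-n}\rho)/\psi$ has nonnegative lower limit at infinity, so it is nonnegative for all $\rho\ge1$. Along $z=(0,t)$ we have $\sinh\rho\sim t/2$, and the limit in~\eqref{eq:limit} is at least $\varepsilon$.

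Every minimizer therefore has $D\equiv0$. It is standard by Lemma~\ref{lem:rigid}, and congruent to $\Omega^\circ$ in the stated sense by Lemma~\ref{lem:exist}.
\end{proof}

The argument needs a fitted model for every volume vector that a competitor might produce on the sphere, and admissibility supplies these models. Some inadmissible coefficients still have natural spherical candidates. An example is a double bubble with contact angle above $150^\circ$, which can rest on two disjoint disks with its triple junction clear of the wall. Our method does not decide whether such a cluster has least energy.

{\raggedright
}

\appendix

\section{Deferred proofs}

Lemma~\ref{lem:stationary} is the first variation formula for a power diagram.

\begin{proof}
Let $u=\max_if_i$, whose gradient is locally $BV$. By~\eqref{eq:form}, $|\nabla(f_i-f_j)|=\sigma_{ij}$ on $\Sigma_{ij}$. Consider the matrix-valued measure $T=(\operatorname{tr}\nabla^2u)\,\mathrm{Id}-\nabla^2u$ in $K$. It has density $-(n-1)\kappa_i\,\mathrm{Id}$ on $\Omega_i$. On $\Sigma_{ij}$ its surface density is $\sigma_{ij}$ times the tangential projection.

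Integrate each of the two terms of $\int_KT:\nabla X$ by parts once. The interior terms are $\mp\int_K\nabla u\cdot\nabla\operatorname{div}X$, and they cancel. Since $X\cdot N_\alpha=0$ on the wall, the boundary terms combine to give
\[
\int_KT:\nabla X=-\int_{K_\alpha}(\nabla u\cdot N_\alpha)\operatorname{div}_{K_\alpha}X .
\]
On $S_{i\alpha}$ we have $\nabla u\cdot N_\alpha=(f_i,g_\alpha)$, again by~\eqref{eq:form}. This is the required identity.
\end{proof}

Lemma~\ref{lem:flat} expresses $z$-volumes and $z$-areas as integrals over flat polyhedra.

\begin{proof}
Choose orthonormal spacelike $e_1,\dots,e_{n+1}\in\Q$ such that $\phi_l=u_l\cdot e$, where $e=(e_1,\dots,e_{n+1})$. The elements of $\Q$ with square $-1$ are the functions $\pm1/\omega_z$, so the orthogonal complement of the $e_l$ is spanned by some $1/\omega_{z_0}$. By~\eqref{eq:hat}, $\eta=\omega_{z_0}e$ is $\xi_{z_0}$ followed by an orthogonal map. Put $\zeta=\hat e(z)$ and $p=\sqrt{1+|\zeta|^2}$. Expanding $1/\omega_z$ in our basis gives $\omega_z=\omega_{z_0}/(p-\eta\cdot\zeta)$.

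For $s>0$ and any unit vector $\eta$,
\[
\int_0^\infty\frac{r^s\,dr}{(1+|r\eta-\zeta|^2)^{s+1/2}}
=\int_0^\infty\frac{r^{-1/2}\,dr}{(r-2\eta\cdot\zeta+p^2/r)^{s+1/2}}
=\frac{B_s}{2^s(p-\eta\cdot\zeta)^s}.
\]
For the last step, average the integral with its image under $r\mapsto p^2/r$ and substitute $u=\sqrt r-p/\sqrt r$.

The map $\eta$ identifies the first set in the lemma with the intersection of $\Sph^n$ and the cone $\{Y:(u_l\cdot Y)_l\in C\}$. Integrate the last formula over this intersection, with $s=n$ for volume and $s=n-1$ for area. In polar coordinates, the results are the integrals of $\mu(Y-\zeta)$ and $\tilde\mu(Y-\zeta)$ over the cone. Since $u_l\cdot\zeta=\hat\phi_l(z)$, translation by $-\zeta$ completes the proof.
\end{proof}

Lemma~\ref{lem:exist} asserts that standard clusters exist and are determined by their volumes.

\begin{proof}
We first prescribe $\kappa\in(0,\infty)^k$. The constant function $1$ is null, and $(f,1)$ is the coefficient $\kappa$ of $f$. Take elements $f'_i,g'_\alpha$ of $\Q$ with the Gram matrix of $w_i,\nu_\alpha$. Their span is spacelike. It contains a unique vector whose products with the $f'_i$ are $\kappa_i$ and whose products with the $g'_\alpha$ vanish. Adding a suitable timelike vector orthogonal to the span gives a null vector $e$ with the same products. By Witt's theorem, an isometry of $\Q$ takes the $g'_\alpha$ to the $g_\alpha$ and $e$ to $1$. It takes the $f'_i$ to a fitted family with the prescribed $\kappa_i$.

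By Witt's theorem again, any two such families differ by an isometry of $\Q$ that fixes $1$ and each $g_\alpha$. The isometries fixing $1$ are those induced by Euclidean isometries. So it remains to show that the volumes determine a unique $\kappa$.

Apply Lemma~\ref{lem:flat} at $z=(0,t)$, rescale $Y$ by $t/2$, and let $t\to\infty$. The rescaled cells with $i\ge1$ stay away from the origin. By dominated convergence, the Euclidean volume vector is $-\operatorname{grad}\Psi_\infty(\kappa)$, where
\[
\Psi_\infty(\kappa)=\frac{2^n}{B_n}\int_{P_0}\max\bigl(0,\ \max_{i\ge1}(w_i\cdot Y-\kappa_i)\bigr)\,|Y|^{-2n-1}\,dY .
\]
This nonnegative function is strictly convex on $(0,\infty)^k$, by the Hessian formula in the proof of Lemma~\ref{lem:profile}. It tends to infinity whenever some $\kappa_i\to0$, because $P_0\cap\{w_i\cdot Y>0\}$ is a cone with interior and $|Y|^{-2n}$ is not integrable at the origin of $\R^{n+1}$. Hence, for each positive $v$, the function $\Psi_\infty(\kappa)+\kappa\cdot v$ has exactly one critical point. This is the unique $\kappa$ whose standard cluster has volumes $v$.
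\end{proof}

\end{document}
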